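\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\F{\mathbb F}
\def\Q{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\def\AAa{\mathcal A}
\def\RR{\mathcal R}
\def\loc{\mathrm{loc}}
\def\oP{o_{\P}}

\begin{document}

\title[Regularity of the Lyapunov Exponents]{$C^{1,1}$ Regularity of the Lyapunov Exponents of Brownian Motion in a Poissonian Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quenched Lyapunov exponents and the quenched rate function of Brownian motion in a Poissonian potential have a locally Lipschitz gradient away from the origin. This holds in every dimension $d\geq2$, at every intensity, and for every bounded measurable obstacle with compact support. It follows that the quenched free energy is strictly convex in the ballistic phase, with a quadratic modulus, and that the limit shape has finite positive curvature in a positive fraction of all directions. We also determine exactly the slopes for which a corrector exists. A corresponding regularity result is obtained for viscous Hamilton--Jacobi equations in a class of time independent Poissonian media.
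\end{abstract}

\maketitle

\section{Introduction and Results}

The cost of a long crossing of a random medium is described to leading order by a deterministic convex function. For a medium that is only stationary and ergodic, this function may well have corners, see \cite{HM95}. For media with fast decay of correlations it has long been conjectured to be differentiable and strictly convex, with quadratic behaviour, see \cite{BK18} and the introduction of \cite{BD24}. In this article we prove differentiability and the quadratic upper bound, in all directions and all dimensions $d\geq2$, for Sznitman's model of Brownian motion among soft Poissonian obstacles.

Let $\Omega$ be the space of locally finite point measures on $\R^d$ with the vague topology, and let $\P$ be the Poisson law of intensity $\nu>0$. We write $\tau_x\omega$ for the configuration $\omega$ translated by $-x$, and $T\omega$ for its image under an invertible linear map $T$. An obstacle $W:\R^d\to[0,\infty)$ generates the potential
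\[
V_\omega(x):=\sum_{z\in\omega}W(x-z).
\]
Let $Z$ be a standard Brownian motion, started from $x$ under $P_x$. Let $H(y)$ be its entrance time into the closed unit ball around $y$. For $\lambda\geq0$ set
\[
M_t:=\exp\Big\{-\int_0^t(\lambda+V_\omega(Z_s))\,ds\Big\},\qquad
e_\lambda(x,y,\omega):=E_x\big[M_{H(y)},\,H(y)<\infty\big].
\]

\subsection*{Assumptions}
Throughout, $d\geq2$ and $W$ satisfies the following condition.
\begin{itemize}
\item[(W)] $W$ is bounded and measurable, vanishes outside a ball $B(0,a)$, and $\int W>0$.
\end{itemize}
Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $d$, $\nu$ and $W$.

\subsection*{Lyapunov exponents and large deviations}
The following is due to Sznitman, see \cite[Theorem 0.2]{Szn94} and \cite[Section 5.2]{Szn98}. Extensions to other potentials are given in \cite{BL20}.

\begin{theorem}[Sznitman]\label{t:shape}
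For each $\lambda\geq0$ there is a deterministic norm $\alpha_\lambda$ on $\R^d$ such that, $\P$-a.s.\ and in $L^1(\P)$,
\begin{equation}\label{e:shape}
\lim_{|y|\to\infty}\frac1{|y|}\,\big|\ln e_\lambda(0,y,\omega)+\alpha_\lambda(y)\big|=0.
\end{equation}
The function $(\lambda,y)\mapsto\alpha_\lambda(y)$ is continuous, it is concave and increasing in $\lambda$, and
\begin{equation}\label{e:size}
c\sqrt{1+\lambda}\,|y|\leq\alpha_\lambda(y)\leq C\sqrt{1+\lambda}\,|y|.
\end{equation}
\end{theorem}

The norms $\alpha_\lambda$ are the quenched Lyapunov exponents. By \cite[Theorem 0.1]{Szn94}, for Brownian motion killed at rate $V_\omega$ and conditioned to survive until time $t$, the variable $Z_t/t$ satisfies $\P$-a.s.\ a large deviation principle with the convex rate function
\[
I(y):=\sup_{\lambda\geq0}\,(\alpha_\lambda(y)-\lambda).
\]
If $W$ is radial, then $\alpha_\lambda$ is a multiple of the Euclidean norm. For general $W$, even for smooth $W$, we know of no earlier result that excludes corners.

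\subsection*{Differentiability in other models}
The closest earlier work is that of Bakhtin and Dow. They prove differentiability of the shape function for directed polymers in discrete time and one space dimension \cite{BD23a}, for first order Hamilton--Jacobi equations in space-time Poissonian media with $C^2$ obstacles \cite{BD23b}, and for continuous first passage percolation \cite{BD24}. Bakhtin and Edidin \cite{BE26} treat a directed zero temperature model with a piecewise smooth Lagrangian. For planar lattice models see the recent preprints \cite{OAI26,JRS26}.

We use two ideas of Bakhtin and Dow. One is to compare different directions by linear maps that preserve the Poisson law. The other is that convexity turns a one-sided second order estimate into differentiability. Their proofs transform individual paths and expand the energy of each path. This is not possible here, for two reasons: the image of Wiener measure under a shear is singular to Wiener measure, and $W$ has no derivatives.

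\section*{Results}

\subsection*{Regularity}
The main result is the following.

\begin{theorem}\label{t:main}
Assume {\rm(W)} and $d\geq2$. For all $\lambda\geq0$, $y\in\R^d\setminus\{0\}$ and $z\in\R^d$,
\begin{align}
0\leq\alpha_\lambda(y+z)+\alpha_\lambda(y-z)-2\alpha_\lambda(y)&\leq C\sqrt{1+\lambda}\;\frac{|z|^2}{|y|},\label{e:main1}\\
0\leq I(y+z)+I(y-z)-2I(y)&\leq C\Big(1+\frac1{|y|}\Big)|z|^2.\label{e:main2}
\end{align}
In particular, $\alpha_\lambda$ and $I$ belong to $C^{1,1}_\loc(\R^d\setminus\{0\})$.
\end{theorem}

The potential is not truncated, the disorder need not be weak, and $\lambda=0$ is allowed. The dependence on $\lambda$ and $|y|$ cannot be improved, as one sees from \eqref{e:size} by taking for $|z|$ a large multiple of $|y|$.

In the proof a crossing is represented by a density $m$ and a current $j$, with action
\begin{equation}\label{e:action}
\AAa_q(m,j):=\int_{\R^d}\Big(\frac{|j|^2}{2m}+\frac{|\nabla m|^2}{8m}+qm\Big)\,dx,\qquad q=\lambda+V_\omega .
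\end{equation}
This is a finite distance version of the functional in the variational formulas of Schroeder \cite{Sch88} for periodic potentials and of Rue\ss{} \cite{Rue14} for bounded regular stationary potentials. A pair $(m,j)$ can be deformed linearly at finite cost. Moreover, both derivatives with respect to the deformation can be placed on $m$ instead of $W$. The main estimate, Proposition \ref{p:obstacles}, controls the second derivatives of $m$ near the obstacles.

\subsection*{Quenched free energy}
Introduce
\[
K_\lambda:=\{h\in\R^d:\ h\cdot y\leq\alpha_\lambda(y)\text{ for all }y\},\qquad
\Lambda(h):=\sup_{y}\,(h\cdot y-I(y)).
\]
The function $\Lambda$ is the quenched free energy, that is, the exponential growth rate of $E_0[\exp\{h\cdot Z_t-\int_0^tV_\omega(Z_s)ds\}]$. It vanishes exactly on $K_0$, and the drifts $h\notin K_0$ form the ballistic phase, see \cite[Section 5.4]{Szn98}.

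\begin{corollary}\label{c:convex}
{\rm(i)} Let $h\in\partial K_\lambda$ and let $y$ be an outer unit normal at $h$. Then $K_\lambda$ is contained in the closed ball of radius $R=C\sqrt{1+\lambda}$ around $h-Ry$.

{\rm(ii)} Let $y$ be a subgradient of $\Lambda$ at $h$. Then for all $h'\in\R^d$,
\[
\Lambda(h')\geq\Lambda(h)+y\cdot(h'-h)+c\min\{1,|y|\}\,|h'-h|^2.
\]
\end{corollary}

The subgradients of $\Lambda$ at $h$ are the zeros of the rate function of the motion with drift $h$. Hence two different drifts never share a nonzero velocity.

\subsection*{Directions of curvature}
The Hessian of a norm may vanish almost everywhere, even if the norm is $C^1$ and strictly convex. A Lipschitz gradient rules this out.

\begin{corollary}\label{c:curv}
For each $\lambda\geq0$ there is a set of unit vectors $y$, of surface measure at least $c$, at which $\alpha_\lambda$ is twice differentiable and
\[
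c\sqrt{1+\lambda}\,|z|^2\leq z\cdot D^2\alpha_\lambda(y)z\leq C\sqrt{1+\lambda}\,|z|^2\qquad\text{for all }z\perp y.
\]
\end{corollary}

We do not prove the other half of the conjecture, namely strict convexity of the unit ball of $\alpha_\lambda$ in every direction.

\subsection*{Correctors}
A corrector for $(h,\lambda)$ in the environment $\omega$ is a solution $\chi$ of
\begin{equation}\label{e:cell}
\tfrac12\Delta\chi+\tfrac12|h+\nabla\chi|^2-V_\omega=\lambda\ \text{ on }\R^d,\qquad \chi(x)=o(|x|)\ \text{ as }|x|\to\infty.
\end{equation}
In stationary ergodic media correctors need not exist \cite{LS03}. Under uniform Lipschitz bounds, Cardaliaguet and Souganidis \cite{CS17} construct them at the extreme points of the sublevel sets of the effective Hamiltonian. In the absence of radial symmetry this leaves open which slopes are covered. For the present model we obtain the complete answer.

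\begin{corollary}\label{c:corr}
Let $\lambda\geq0$. If $h\notin\partial K_\lambda$, then $\P$-a.s.\ \eqref{e:cell} has no solution. If $h\in\partial K_\lambda$, then there is a probability measure on pairs $(\omega,\chi)$ satisfying \eqref{e:cell} whose first marginal is $\P$ and which is invariant under the maps $(\omega,\chi)\mapsto(\tau_x\omega,\chi(x+\cdot)-\chi(x))$, $x\in\R^d$.
\end{corollary}

By Theorem \ref{t:shape} the sets $\partial K_\lambda$, $\lambda\geq0$, cover the complement of the interior of $K_0$. So a corrector exists precisely for the slopes that are not interior to the flat piece of $\Lambda$.

\subsection*{Viscous Hamilton--Jacobi equations}
In bounded smooth media the deformation argument applies to general Lagrangians. Let $L:\R^d\times\Omega\to\R$ be measurable and convex in the first variable. We assume that for some $c_0,C_0>0$ the following holds $\P$-a.s.
\begin{itemize}
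\item[(L)] $L(b,\omega)\geq c_0|b|^2-C_0$. For every traceless matrix $X$ of norm one, the function $(b,t)\mapsto L(b,e^{tX}\omega)$ is $C^2$ on $\R^d\times[-1,1]$, and
\[
|\partial_b^k\partial_t^lL(b,e^{tX}\omega)|\leq C_0(1+|b|)^{2-k},\qquad 0\leq k+l\leq2.
\]
\end{itemize}
Derivatives of functions on $\Omega$ are taken along the shifts $\tau_x$, in the weak sense. Let $\F$ be the set of probability densities on $(\Omega,\P)$ that are bounded, bounded away from zero, and have bounded first and second derivatives. Let $\Phi_y$ be the set of bounded divergence-free vector fields on $\Omega$ with mean $y$. Set
\begin{equation}\label{e:Lbar}
\bar L(y):=\inf_{f\in\F,\ \phi\in\Phi_y}\E\Big[f\,L\Big(\frac{\phi+\nabla f/2}{f},\omega\Big)\Big].
\end{equation}
Let $\mathcal H(\cdot,\omega)$ and $\bar{\mathcal H}$ be the Legendre transforms of $L(\cdot,\omega)$ and $\bar L$. Then $\bar{\mathcal H}$ is the expression of Kosygina, Rezakhanlou and Varadhan \cite{KRV06} for the effective Hamiltonian of
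$\partial_tu=\frac\epsilon2\Delta u+\mathcal H(\nabla u,\tau_{x/\epsilon}\omega)$.
Their drift $b$ with invariant density $f$ is written here as $(\phi+\nabla f/2)/f$. We only use the definition \eqref{e:Lbar}.

\begin{theorem}\label{t:HJ}
Assume {\rm(L)} and $d\geq2$. There is $C=C(d,c_0,C_0)$ such that
\[
0\leq\bar L(y+z)+\bar L(y-z)-2\bar L(y)\leq C(1+|y|^{-2})|z|^2\qquad(y\neq0,\ z\in\R^d).
\]
In particular, every $h$ with $\bar{\mathcal H}(h)>\min\bar{\mathcal H}$ is an extreme point of $\{\bar{\mathcal H}\leq\bar{\mathcal H}(h)\}$.
\end{theorem}

Thus the extremality hypothesis of \cite{CS17} holds for all such $h$. As an example, let $\beta>d/2$, let $A_1,\dots,A_k$ be invertible matrices and $a_1,\dots,a_k\in\R^d$, and set
\[
\eta_i(\omega):=\sum_{z\in\omega}(1+|A_iz-a_i|^2)^{-\beta},\qquad L(b,\omega):=\tfrac12|b-F(\eta(\omega))|^2,
\]
where $F\in C_c^\infty(\R^k,\R^d)$. Condition (L) holds because $|\partial_t^l\eta_i(e^{tX}\omega)|\leq C\eta_i(e^{tX}\omega)$ for $l=1,2$. Here $\bar L$ is the quenched rate function of Brownian motion with the random drift $F(\eta(\tau_x\omega))$, see \cite{KRV06,AT14}.

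\subsection*{Organisation of this article}
Section \ref{s:prelim} collects elliptic estimates and a bound for lattice animals. Theorem \ref{t:main} is proved in Section \ref{s:proof}. Appendix \ref{s:app} contains the proofs of the corollaries and of Theorem \ref{t:HJ}.

\section{Notation and Preliminaries}\label{s:prelim}

For a matrix, $|\cdot|$ is the operator norm. A sequence of random variables is $\oP(n)$ if, divided by $n$, it tends to zero in $\P$-probability. Solutions of elliptic equations belong to $W^{2,p}_\loc$ for all $p<\infty$ and satisfy the equation almost everywhere. In particular they are $C^1$.

\begin{lemma}\label{l:local}
Let $\kappa\geq1$ and $r=1/\kappa$. Assume $0\leq q\leq\kappa^2$ on $B(x,2r)$, and let $u,v$ be positive solutions of $\frac12\Delta u=qu$ on this ball. Then, with $C=C(d)$,
\[
\sup_{B(x,r)}|\nabla\ln u|\leq C\kappa,\qquad
\int_{B(x,r)}\big(|\nabla(uv)|+|D^2(uv)|\big)\leq C\kappa^2\int_{B(x,r)}uv .
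\]
\end{lemma}

\begin{proof}
The function $\tilde u:=u(x+r\,\cdot)/u(x)$ solves an equation of the same form on $B(0,2)$, with a potential bounded by one. Harnack's inequality \cite[Theorem 8.20]{GT83} gives $c\leq\tilde u\leq C$ on $B(0,3/2)$. By \cite[Theorem 9.11]{GT83}, $\tilde u$ is bounded in $W^{2,2d}(B(0,1))$, and hence in $C^1$. The same holds for $v$. Now apply the product rule, scale back, and use $\kappa\leq\kappa^2$.
\end{proof}

We restrict attention to configurations for which $\omega(B(0,r))$ grows at most polynomially in $r$. They form a set of full measure, invariant under shifts and invertible linear maps. Let $\lambda>0$ and $q=\lambda+V_\omega$. For bounded, compactly supported $f\geq0$ with $\int f>0$ put
\[
Gf(x):=E_x\Big[\int_0^\infty M_t\,f(Z_t)\,dt\Big].
\]
This function is positive and at most $\|f\|_\infty/\lambda$, and it decays exponentially by comparison with the case $V=0$. The resolvent identity $Gf=(\lambda-\frac12\Delta)^{-1}(f-V_\omega Gf)$ shows that $(q-\frac12\Delta)Gf=f$. Therefore
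\begin{equation}\label{e:log}
\tfrac12\Delta\ln Gf+\tfrac12|\nabla\ln Gf|^2=q-f/Gf .
\end{equation}
By Lemma \ref{l:local} and \eqref{e:log}, the functions $\ln Gf$, $\nabla\ln Gf$ and $\Delta\ln Gf$ grow at most polynomially. These bounds justify the integrations by parts below. In particular $\int f\,Gg=\int g\,Gf$.

Fix a continuous probability density $\rho$ with support in $B(0,1)$. For $y\neq0$ and $n\geq1$ define
\begin{equation}\label{e:uv}
\rho_n:=\rho(\cdot-ny),\qquad u:=G\rho,\qquad v:=G\rho_n,\qquad S:=\tfrac12\ln\frac vu,\qquad \Xi:=\int\rho v=\int\rho_nu .
\end{equation}

\begin{lemma}\label{l:ends}
For fixed $\lambda>0$ and $y\neq0$ one has $-\ln\Xi=n\alpha_\lambda(y)+\oP(n)$ and
\[
\sup_{B(0,2)}\Big|S+\frac n2\alpha_\lambda(y)\Big|+\sup_{B(ny,2)}\Big|S-\frac n2\alpha_\lambda(y)\Big|=\oP(n).
\]
\end{lemma}

\begin{proof}
It suffices to show that each of
\[
\sup_{B(0,2)}|\ln u|,\quad\sup_{B(ny,2)}|\ln v|,\quad
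\sup_{B(0,2)}|\ln v+n\alpha_\lambda(y)|,\quad\sup_{B(ny,2)}|\ln u+n\alpha_\lambda(y)|
\]
is $\oP(n)$. The first two are finite, and their laws do not depend on $n$. By the strong Markov property, $v(0)/e_\lambda(0,ny,\omega)$ lies between the infimum and the supremum of $v$ on $B(ny,1)$. For large $n$, Lemma \ref{l:local} bounds the oscillation of $\ln v$ on $B(0,2)$ by a finite random variable that does not depend on $n$. So the claim for the third quantity follows from \eqref{e:shape}. After a shift by $ny$, the fourth quantity becomes the third with $-y$ in place of $y$.
\end{proof}

For a length $\ell$ and $i\in\Z^d$ consider the three concentric cubes
\[
Q_i:=\ell\,(i+[0,1)^d),\qquad U_i:=\ell\,(i+[-1,2]^d),\qquad O_i:=\ell\,(i+(-2,3)^d).
\]
Put $N_i:=\omega(O_i)$, and call $i$ \emph{occupied} if $\omega(Q_i)\geq1$. Within each of the $5^d$ residue classes of $\Z^d$ modulo $5$, the cubes $O_i$ are disjoint. An \emph{animal} is a finite nearest-neighbour connected subset of $\Z^d$ that contains $0$.

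\begin{lemma}\label{l:animals}
There is $\ell\geq2a+4+\ln(2d)$, depending only on $d,\nu,a$, with the following property. For $\P$-a.e.\ $\omega$ there is $C_\omega<\infty$ such that every animal $\Gamma$ satisfies
\[
\sum_{i\in\Gamma}e^{N_i}\leq C\,\#\{i\in\Gamma:\ i\text{ is occupied}\}+C_\omega .
\]
\end{lemma}

\begin{proof}
There are at most $C(d)^k$ animals of size $k$. For each of them, the probability that at least half of its sites are unoccupied is at most $2^ke^{-\nu\ell^dk/2}$. Fix $\ell$ large. By the Borel--Cantelli lemma, a.s.\ at least half of the sites of every sufficiently large animal are occupied.

We use the following theorem of Cox, Gandolfi, Griffin and Kesten \cite{CGGK93}. Let $(Y_i)_{i\in\Z^d}$ be i.i.d.\ and nonnegative, with a finite moment of some order larger than $d$. Then $\limsup_kk^{-1}\max_{\#\Gamma=k}\sum_{i\in\Gamma}Y_i$ is a.s.\ bounded by a deterministic constant.

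Within one residue class the variables $e^{N_i}$ are i.i.d.\ and have all moments. Complete them by independent copies to an i.i.d.\ field on $\Z^d$, apply the theorem, and sum over the classes. We obtain a.s.\ $\sum_{i\in\Gamma}e^{N_i}\leq C\#\Gamma$ for all sufficiently large animals. The finitely many remaining animals are absorbed into $C_\omega$.
\end{proof}

From now on $\ell$ is fixed as in Lemma \ref{l:animals}.

\section{Proof of the Regularity Theorem}\label{s:proof}

\subsection{Variational Bound}
In this subsection and the next, $\lambda>0$ and $y\neq0$ are fixed, $q=\lambda+V_\omega$, and we use the notation \eqref{e:uv}.

Let $\mu_0,\mu_1$ be bounded probability densities with compact support. A \emph{crossing from $\mu_0$ to $\mu_1$} is a pair consisting of a positive function $m\in C^1(\R^d)$ and a vector field $j\in W^{1,1}_\loc$ such that
\[
\nabla\cdot j=\mu_0-\mu_1,
\]
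$m$ decays exponentially, and $|\nabla m|/m$ and $|j|/m$ grow at most polynomially. This notion does not involve $\lambda$ or $\omega$.

\begin{lemma}\label{l:dual}
{\rm(i)} Every crossing $(m,j)$ from $\mu_0$ to $\mu_1$ satisfies
$\int S\,(\mu_1-\mu_0)\leq\AAa_q(m,j)$.

{\rm(ii)} The pair
\begin{equation}\label{e:mj}
m:=\frac{uv}{\Xi},\qquad j:=m\nabla S=\frac{u\nabla v-v\nabla u}{2\,\Xi}
\end{equation}
is a crossing from $\mu_0:=\rho v/\Xi$ to $\mu_1:=\rho_nu/\Xi$, and
\[
\AAa_q(m,j)=\int S\,(\mu_1-\mu_0)+1=n\alpha_\lambda(y)+\oP(n).
\]
\end{lemma}

\begin{proof}
Let $w:=\frac12\ln(uv)$, so that $\ln u=w-S$ and $\ln v=w+S$. Averaging \eqref{e:log} for $u$ and $v$ gives
\[
\tfrac12\Delta w+\tfrac12|\nabla w|^2+\tfrac12|\nabla S|^2=q-\tfrac12\Big(\frac\rho u+\frac{\rho_n}v\Big).
\]
Let $(m,j)$ be any crossing. Multiply by $m$, integrate by parts, and use $\int S\,(\mu_1-\mu_0)=\int j\cdot\nabla S$. Completing two squares we find
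\begin{equation}\label{e:squares}
\begin{split}
&\AAa_q(m,j)-\int S\,(\mu_1-\mu_0)\\
&\qquad=\frac12\int m\,\bigg(\Big|\frac jm-\nabla S\Big|^2+\Big|\frac{\nabla m}{2m}-\nabla w\Big|^2+\frac\rho u+\frac{\rho_n}v\bigg).
\end{split}
\end{equation}
This proves (i). For the pair \eqref{e:mj} the growth conditions were verified in Section \ref{s:prelim}, and
\[
\Xi\,\nabla\cdot j=u(qv-\rho_n)-v(qu-\rho)=\rho v-\rho_nu .
\]
Both squares in \eqref{e:squares} vanish, so the right-hand side equals $\frac12\int(\mu_0+\mu_1)=1$. The last equality in (ii) follows from Lemma \ref{l:ends}.
\end{proof}

\subsection{Estimate near the Obstacles}
Let $m$ be given by \eqref{e:mj} and set
\[
\RR_n:=\sum_{z\in\omega}\int_{B(z,2a)}\big(|\nabla m|+|D^2m|\big).
\]
Let $\mathcal E_n$ be the event that $\omega$ has no point within distance $3\sqrt d\,\ell+2$ of $0$ or of $ny$. Note that $\inf_n\P[\mathcal E_n]>0$.

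\begin{proposition}\label{p:obstacles}
On $\mathcal E_n$ one has $\RR_n\leq Cn\alpha_\lambda(y)+\oP(n)$. The constant $C$ does not depend on $\lambda$ or $y$.
\end{proposition}

We work on $\mathcal E_n$. If $i$ is occupied, then $\rho$ and $\rho_n$ vanish on $O_i$. So $u$ and $v$ solve the homogeneous equation there. Within distance $2$ of $U_i$ we have $q\leq\kappa_i^2$, where
\[
\kappa_i:=(1+\lambda+\|W\|_\infty N_i)^{1/2}.
\]
Lemma \ref{l:local} therefore gives
\begin{equation}\label{e:osc}
\max_{U_i}u\leq e^{C\kappa_i}\min_{U_i}u,\qquad\max_{U_i}v\leq e^{C\kappa_i}\min_{U_i}v .
\end{equation}
For a point $z$ of $\omega$ in $Q_i$, cover $B(z,2a)$ by balls of radius $1/\kappa_i$ with centres in $B(z,2a)$ and overlap at most $C(d)$. These balls lie in $U_i$. The second estimate of Lemma \ref{l:local} yields
\begin{equation}\label{e:R1}
\RR_n\leq C\sum_{i\text{ occupied}}N_i\,\kappa_i^2\int_{U_i}m .
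\end{equation}

The weights $N_i\kappa_i^2$ are unbounded, so we must show that $m$ does not concentrate where they are large. To this end we return to paths. Let $P_\rho:=\int\rho(x)P_x\,dx$, and define a probability measure on paths $Z$ with a lifetime $\zeta\in[0,\infty)$ by
\[
\hat P(dZ,d\zeta):=\Xi^{-1}M_\zeta\,\rho_n(Z_\zeta)\,P_\rho(dZ)\,d\zeta .
\]
For every stopping time $\sigma$, the strong Markov property gives
\begin{equation}\label{e:stop}
\hat P[\sigma\leq\zeta]=\Xi^{-1}E_\rho[M_\sigma v(Z_\sigma),\,\sigma<\infty].
\end{equation}
Let $H_i$ be the entrance time into $U_i$, and let $\Gamma:=\{i:H_i\leq\zeta\}$. This set is an animal. Indeed, $Z_0\in U_0$, each set $\{i:x\in U_i\}$ is a discrete box, the boxes of two nearby points $x$ intersect, and $Z$ is continuous.

\begin{lemma}\label{l:time}
On $\mathcal E_n$, every occupied $i$ satisfies
\[
N_i\,\kappa_i^2\int_{U_i}m\leq C\sqrt{1+\lambda}\;e^{N_i}\,\hat P[i\in\Gamma].
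\]
\end{lemma}

\begin{proof}
Let $\epsilon:=1/(2\kappa_i)$ and $g:=qv1_{U_i}$. Since $\frac12\Delta v\leq qv$ on $\R^d$ and $s\mapsto s^{1-\epsilon}$ is increasing and concave,
\[
(q-\tfrac12\Delta)\,v^{1-\epsilon}\geq\epsilon\,q\,v^{1-\epsilon}.
\]
Hence $\psi:=\epsilon^{-1}(\max_{U_i}v)^\epsilon\,v^{1-\epsilon}$ satisfies $(q-\frac12\Delta)\psi\geq g$. As $\psi\geq0$ and $Gg$ vanishes at infinity, the maximum principle gives $Gg\leq\psi$. By \eqref{e:osc} it follows that $Gg\leq C\kappa_iv$ on $U_i$. The symmetry of $G$, the strong Markov property and \eqref{e:stop} now give
\begin{equation}\label{e:qm}
\int_{U_i}qm=\frac1\Xi\int\rho\,Gg=\frac1\Xi E_\rho\big[M_{H_i}\,Gg(Z_{H_i}),\,H_i<\infty\big]\leq C\kappa_i\,\hat P[i\in\Gamma].
\end{equation}

If $\lambda\geq1$, the claim follows from \eqref{e:qm}, the bound $q\geq\lambda$, and
$N_i\kappa_i^3/\lambda\leq C\sqrt\lambda\,N_i^{5/2}$.

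Let $\lambda<1$. The cube $U_i$ contains the whole support of an obstacle. So by \eqref{e:osc},
\[
\int_{U_i}qm\geq\|W\|_1\min_{U_i}m\geq c\,e^{-C\kappa_i}\int_{U_i}m .
\]
In this case $\kappa_i\leq C\sqrt{N_i}$, and therefore $N_i\kappa_i^3e^{C\kappa_i}\leq Ce^{N_i}$. The claim follows again from \eqref{e:qm}.
\end{proof}

The next lemma is a variant of an estimate of Sznitman \cite{Szn95} for the animal attached to a crossing path. We include a proof in order to follow the dependence on $\lambda$.

\begin{lemma}\label{l:count}
On $\mathcal E_n$,
\[
\hat E\big[\#\{i\in\Gamma:\ i\text{ is occupied}\}\big]\leq\frac{C}{\sqrt{1+\lambda}}\Big(1+\ln^+\frac{\|\rho\|_\infty}{\lambda\,\Xi}\Big).
\]
\end{lemma}

\begin{proof}
Let $i$ be occupied and let $\sigma$ be the exit time from $O_i$. We claim that
\begin{equation}\label{e:kill}
\sup_{x\in U_i}E_x[M_\sigma]\leq e^{-\gamma},\qquad\gamma:=c\sqrt{1+\lambda}.
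\end{equation}
Before time $\sigma$ some coordinate of $Z$ has to move by $\ell$. For $\lambda\geq1$ this gives $E_x[M_\sigma]\leq2d\,e^{-\ell\sqrt{2\lambda}}\leq e^{-\sqrt\lambda}$.

For $\lambda<1$ choose a point $z$ of $\omega$ in $Q_i$ and put $Y:=\int_0^{\sigma\wedge1}W(Z_s-z)\,ds$. The Dirichlet heat kernel of $O_i$ is bounded below by a positive constant on $[\frac12,1]\times U_i\times U_i$. Hence $E_x[Y]\geq c\|W\|_1$. Since $Y\leq\|W\|_\infty$, we have $1-M_\sigma\geq1-e^{-Y}\geq cY$. This proves \eqref{e:kill}.

Let $J$ be the set of occupied sites in one residue class modulo $5$. Put $\sigma_0:=0$. To define $\sigma_k$, wait from time $\sigma_{k-1}$ on until $Z$ is in some $U_i$ with $i\in J$, and then wait until $Z$ leaves the corresponding $O_i$. The cubes $O_i$, $i\in J$, are disjoint, and $\hat P$-a.s.\ none of them contains $Z_\zeta$. Therefore $\#(\Gamma\cap J)\geq k$ implies $\sigma_k\leq\zeta$. By \eqref{e:stop}, \eqref{e:kill} and $v\leq\|\rho\|_\infty/\lambda$,
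\[
\hat P[\#(\Gamma\cap J)\geq k]\leq\min\Big\{1,\ \frac{\|\rho\|_\infty}{\lambda\,\Xi}\,e^{-\gamma k}\Big\}.
\]
Since $\sum_{k\geq1}\min\{1,se^{-\gamma k}\}\leq(1+\ln^+s)/\gamma$, summation over $k$ and over the residue classes proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:obstacles}]
By \eqref{e:R1} and Lemmas \ref{l:time}, \ref{l:animals} and \ref{l:count}, on $\mathcal E_n$ we have
\[
\RR_n\leq C\sqrt{1+\lambda}\;\hat E\Big[\sum_{i\in\Gamma}e^{N_i}\Big]
\leq C\Big(1+\ln^+\frac{\|\rho\|_\infty}{\lambda\,\Xi}\Big)+C\sqrt{1+\lambda}\;C_\omega .
\]
By Lemma \ref{l:ends} the right-hand side is $Cn\alpha_\lambda(y)+\oP(n)$.
\end{proof}

\subsection{Deformation}
For fixed $y\neq0$ we call $\theta\in\R$ a \emph{supergradient at} $\lambda\geq0$ if $\alpha_{\lambda'}(y)\leq\alpha_\lambda(y)+\theta(\lambda'-\lambda)$ for all $\lambda'\geq0$.

\begin{proposition}\label{p:deform}
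Let $y\neq0$, $\lambda\geq0$, and let $\theta$ be a supergradient at $\lambda$. Let $X$ be a traceless matrix with $|X|\leq1/2$. Then for all $\lambda_+,\lambda_-\geq0$,
\begin{equation}\label{e:deform}
\alpha_{\lambda_+}(e^Xy)+\alpha_{\lambda_-}(e^{-X}y)\leq(2+C|X|^2)\,\alpha_\lambda(y)+\theta\,(\lambda_++\lambda_--2\lambda).
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume $\lambda_\pm>0$. Suppose first that $\lambda>0$ and that $\lambda'\mapsto\alpha_{\lambda'}(y)$ is differentiable at $\lambda$, so that $\theta$ is its derivative. Let $(m,j)$ be the crossing \eqref{e:mj}.

For $\lambda'>0$, apply Lemma \ref{l:dual}(i) and Lemma \ref{l:ends}, both with the potential $\lambda'+V_\omega$, to this crossing. Together with Lemma \ref{l:dual}(ii) they give
\[
n\alpha_{\lambda'}(y)\leq n\alpha_\lambda(y)+(\lambda'-\lambda)\int m+\oP(n).
\]
Taking $\lambda'$ close to $\lambda$ on either side, we conclude that
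\begin{equation}\label{e:mass}
\int m=n\theta+\oP(n).
\end{equation}

For $|t|\leq1$ let $T_t:=e^{tX}$. Then $\det T_t=1$ and $|T_t|<2$. Define
\[
m_t:=m\circ T_{-t},\qquad j_t:=T_t\,(j\circ T_{-t}).
\]
Since $\nabla\cdot j_t=(\nabla\cdot j)\circ T_{-t}$, this is a crossing between probability densities supported in $B(0,2)$ and in $B(nT_ty,2)$. We evaluate its action in the environment $T_t\omega$. There the centres of the obstacles have moved, but their shape is still $W$. A change of variables gives
\begin{align*}
\Psi(t)&:=\AAa_{\lambda+V_{T_t\omega}}(m_t,j_t)\\
&\phantom{:}=\int\Big(\frac{|T_tj|^2}{2m}+\frac{|T_{-t}^{\top}\nabla m|^2}{8m}+\lambda m\Big)+\sum_{z\in\omega}\int W(x)\,m(z+T_{-t}x)\,dx .
\end{align*}

We estimate the second difference $\Psi(1)+\Psi(-1)-2\Psi(0)$. The first integral contributes at most $C|X|^2\Psi(0)$. For a smooth function $f$ and $|x|<a$,
\[
|\partial_t^2f(z+T_{-t}x)|\leq C|X|^2\,\big(|\nabla f|+|D^2f|\big)(z+T_{-t}x).
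\]
Integrating against $(1-|t|)W(x)\,dt\,dx$ and substituting $x'=z+T_{-t}x$, we get
\begin{align*}
\int W(x)\,\big(f(z+T_{-1}x)+f(z+T_1x)&-2f(z+x)\big)\,dx\\
&\leq C|X|^2\int_{B(z,2a)}\big(|\nabla f|+|D^2f|\big).
\end{align*}
By mollification this extends to $f=m\in W^{2,p}_\loc$. Hence
\begin{equation}\label{e:Psi}
\Psi(1)+\Psi(-1)\leq2\Psi(0)+C|X|^2\,(\Psi(0)+\RR_n).
\end{equation}

Each of the configurations $T_{\pm1}\omega$ has law $\P$. We may therefore apply Lemma \ref{l:dual}(i) and Lemma \ref{l:ends} with $(T_{\pm1}\omega,\lambda_\pm,T_{\pm1}y)$ in place of $(\omega,\lambda,y)$. For the crossings $(m_{\pm1},j_{\pm1})$ this gives
\[
n\alpha_{\lambda_\pm}(e^{\pm X}y)\leq\Psi(\pm1)+(\lambda_\pm-\lambda)\int m+\oP(n).
\]
Add the two inequalities and insert \eqref{e:Psi}, \eqref{e:mass}, Lemma \ref{l:dual}(ii) and Proposition \ref{p:obstacles}. After division by $n$ we obtain \eqref{e:deform} on $\mathcal E_n$, up to an error that tends to zero in probability. Both sides of \eqref{e:deform} are deterministic and $\inf_n\P[\mathcal E_n]>0$. So \eqref{e:deform} holds.

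Now let $\lambda>0$ be arbitrary. Approximate it from the right and from the left by points of differentiability. By concavity, \eqref{e:deform} follows when $\theta$ is one of the two one-sided derivatives. The inequality is affine in $\theta$, so it holds for every supergradient.

Finally let $\lambda=0$. The right derivative at $0$ is at most $\theta$, hence finite. Approximation from the right gives \eqref{e:deform} with this derivative in place of $\theta$. As $\lambda_++\lambda_-\geq0$, it also holds for $\theta$.
\end{proof}

\subsection{Second Differences}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{t:main}]
The lower bounds express convexity. Let $y\neq0$, and let $X$ be traceless with $|X|\leq1/2$. Proposition \ref{p:deform} with $\lambda_\pm=\lambda>0$ and \eqref{e:size} give
\begin{equation}\label{e:alphaX}
\alpha_\lambda(e^Xy)+\alpha_\lambda(e^{-X}y)-2\alpha_\lambda(y)\leq C\sqrt{1+\lambda}\,|y|\,|X|^2 .
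\end{equation}
By continuity this also holds for $\lambda=0$.

By \eqref{e:size} the supremum defining $I(y)$ is attained at some $\lambda^*\geq0$. Since $I(y)\geq0$, we have $\lambda^*\leq C\sqrt{1+\lambda^*}\,|y|$, and so $\sqrt{1+\lambda^*}\leq C(1+|y|)$. In particular, for all $y'$,
\begin{equation}\label{e:Ilip}
I(y)-I(y')\leq\alpha_{\lambda^*}(y-y')\leq C(1+|y|)\,|y-y'| .
\end{equation}
The number $\theta=1$ is a supergradient at $\lambda^*$. Subtract $\lambda_++\lambda_-$ in \eqref{e:deform} and take the supremum over $\lambda_\pm$. This gives
\begin{equation}\label{e:IX}
I(e^Xy)+I(e^{-X}y)-2I(y)\leq C(1+|y|)\,|y|\,|X|^2 .
\end{equation}

Let $|z|\leq|y|/4$. Since $d\geq2$, there is a unit vector $\xi\perp y$. Define
\begin{equation}\label{e:X}
Xx:=|y|^{-2}\big((x\cdot y)\,z-(z\cdot y)(x\cdot\xi)\,\xi\big).
\end{equation}
This matrix is traceless, $Xy=z$, and $|X|\leq2|z|/|y|\leq1/2$. Moreover,
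\[
|e^{\pm X}y-(y\pm z)|\leq|X|^2|y|\leq4|z|^2/|y| .
\]
Now \eqref{e:main1} follows from \eqref{e:alphaX} and \eqref{e:size}, and \eqref{e:main2} follows from \eqref{e:IX} and \eqref{e:Ilip}.

If $|z|>|y|/4$, then $|y\pm z|\leq5|z|$ and $|z|\leq4|z|^2/|y|$. In this case both bounds follow from $\alpha_\lambda(y\pm z)\leq C\sqrt{1+\lambda}\,|z|$ and $I(y\pm z)\leq C(|z|+|z|^2)$.

By \eqref{e:main1} and \eqref{e:main2}, the Hessians of the mollifications of $\alpha_\lambda$ and $I$ remain bounded on compact subsets of $\R^d\setminus\{0\}$. This proves the last assertion.
\end{proof}

\section{Appendix}\label{s:app}

\subsection{Convexity and Curvature}
Let $f$ be a convex function, let $h$ be a subgradient at $y$, and suppose $f(y+z)+f(y-z)-2f(y)\leq k|z|^2$ for all $z$. Since $f(y-z)\geq f(y)-h\cdot z$, we have $f(y+z)\leq f(y)+h\cdot z+k|z|^2$. Test the Legendre transform $f^*(h')$ at $y+z$ with $z=(h'-h)/(2k)$. This gives
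\begin{equation}\label{e:legendre}
f^*(h')\geq f^*(h)+y\cdot(h'-h)+\frac{|h'-h|^2}{4k}\qquad\text{for all }h'.
\end{equation}

\begin{proof}[Proof of Corollary \ref{c:convex}]
In (i), $h$ is a subgradient of $\alpha_\lambda$ at $y$, and the Legendre transform of $\alpha_\lambda$ vanishes on $K_\lambda$. Apply \eqref{e:legendre} with $k=C\sqrt{1+\lambda}$. For $h'\in K_\lambda$ it reads $|h'-h+2ky|\leq2k$.

In (ii) the case $y=0$ is trivial. Otherwise $h$ is a subgradient of $I$ at $y$, and we apply \eqref{e:legendre} with $k=C(1+1/|y|)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:curv}]
Let $f:=\alpha_\lambda/\sqrt{1+\lambda}$. The map $\nabla f$ is homogeneous of degree zero and is $C$-Lipschitz on the unit sphere. By \eqref{e:size} it maps the sphere onto the boundary of a convex body that contains $B(0,c)$. By Rademacher's theorem $D^2f(y)$ exists for almost every unit vector $y$. It annihilates $y$, and its eigenvalues lie in $[0,C]$.

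Let $J(y)$ be the determinant of $D^2f(y)$ on $y^\perp$. The area formula gives $\int_{S^{d-1}}J\geq c$. Since $J\leq C$, it follows that $J\geq c$ on a set of measure at least $c$. On this set all eigenvalues on $y^\perp$ are bounded below by a positive constant.
\end{proof}

\subsection{Correctors}
The construction below follows the averaging method of Damron and Hanson \cite{DH14} and the extreme point argument of \cite{CS17}. We give the details because our potential is unbounded and in general discontinuous.

\begin{lemma}\label{l:slope}
Let $\omega$ satisfy \eqref{e:shape}. Let $u$ be a positive solution of $\frac12\Delta u=(\lambda+V_\omega)u$ on $\R^d$ with $\ln u(x)=\xi\cdot x+o(|x|)$. Then $\xi\in\partial K_\lambda$.
\end{lemma}

\begin{proof}
By It\^o's formula for $W^{2,p}_\loc$ functions, $M_tu(Z_t)$ is a positive local martingale. Hence $u(0)\geq e_\lambda(0,y,\omega)\inf_{B(y,1)}u$ for all $y$, and \eqref{e:shape} gives $\xi\in K_\lambda$.

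Cover $\partial B(0,r)$ by at most $Cr^{d-1}$ unit balls with centres $y_k\in\partial B(0,r)$. Stopping at the exit time from $B(0,r)$ gives
\[
u(0)\leq\sum_ke_\lambda(0,y_k,\omega)\sup_{B(y_k,1)}u .
\]
If $\xi$ were an interior point of $K_\lambda$, the right-hand side would tend to zero as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:corr}]
The first assertion is Lemma \ref{l:slope} applied to $u(x)=e^{h\cdot x+\chi(x)}$.

Let $h\in\partial K_\lambda$ have outer unit normal $y_0$. By Theorem \ref{t:main}, $h=\nabla\alpha_\lambda(y_0)$. The function $e_\lambda(\cdot,y,\omega)$ is positive and continuous, and it solves $\frac12\Delta u=(\lambda+V_\omega)u$ outside $\overline{B(y,1)}$. Put
\[
F_y(x,\omega):=\ln e_\lambda(x,y,\omega)-\ln e_\lambda(0,y,\omega).
\]
For $0<\delta<1/2$ let $Y$ be independent of $\omega$, with a smooth density $\psi$ supported in $B(y_0,\delta)$. Let $\Q_n^\delta$ be the law of $(\omega,F_{nY})$ on $\Omega\times C(\R^d)$. By Lemma \ref{l:local}, $\Q^\delta_n$-a.s.,
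\begin{equation}\label{e:grad}
|\nabla F(x)|\leq C\big(1+\lambda+\omega(B(x,a+2))\big)^{1/2}
\end{equation}
for $|x|<n/2-3$. Hence the sequence $(\Q_n^\delta)_n$ is tight, and for each $x$ the variable $F(x)$ is uniformly integrable for large $n$. Let $\Q^\delta$ be a limit point. Its first marginal is $\P$, and it has three further properties.

First, $e^F$ solves the equation on $\R^d$ almost surely. Indeed, for $\varphi\in C_c^\infty(\R^d)$ the map
\[
(\omega,F)\mapsto\int e^F(\tfrac12\Delta\varphi-\lambda\varphi)-\sum_{z\in\omega}\int W(x-z)\varphi(x)e^{F(x)}\,dx
\]
is continuous, because the last integral is a continuous function of $z$ with fixed compact support. It vanishes $\Q^\delta_n$-a.s.\ for large $n$. So $e^F$ is $\Q^\delta$-a.s.\ a distributional solution, and hence a solution. In particular \eqref{e:grad} holds for all $x$.

Second, $\Q^\delta$ is invariant under $(\omega,F)\mapsto(\tau_x\omega,F(x+\cdot)-F(x))$. This follows from the identity $F_y(x+\cdot,\omega)-F_y(x,\omega)=F_{y-x}(\cdot,\tau_x\omega)$, since the total variation distance between the laws of $nY-x$ and $nY$ tends to zero.

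Third, we compute the mean. By Theorem \ref{t:shape}, $b(y):=-\E\ln e_\lambda(0,y,\cdot)$ equals $\alpha_\lambda(y)+o(|y|)$. The expectation of $F(x)$ under $\Q_n^\delta$ is
\[
\int\big(b(ny)-b(ny-x)\big)\psi(y)\,dy=\int b(ny)\big(\psi(y)-\psi(y+x/n)\big)\,dy .
\]
It converges to $-\int\alpha_\lambda\,x\cdot\nabla\psi=x\cdot\int\psi\nabla\alpha_\lambda$, which is therefore the expectation under $\Q^\delta$.

By \eqref{e:grad} we can take a further limit point $\Q$ as $\delta\to0$. It has the same marginal and the first two properties. As $\nabla\alpha_\lambda$ is continuous at $y_0$, we have $\E_\Q[F(x)]=h\cdot x$.

Under $\Q$ the field $\nabla F$ is stationary, has mean $h$, and has moments of all orders. Let $\xi$ be the conditional expectation of $\nabla F(0)$ given the invariant $\sigma$-field. By the ergodic theorem, $\Q$-a.s.\ $(\nabla F)(r\,\cdot)$ converges to $\xi$ weakly in $L^{2d}_\loc$ as $r\to\infty$. The compact embedding of $W^{1,2d}$ into the continuous functions then gives $F(x)=\xi\cdot x+o(|x|)$.

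By Lemma \ref{l:slope}, $\xi\in K_\lambda$ almost surely. Its mean $h$ is an extreme point of $K_\lambda$ by Corollary \ref{c:convex}(i). Hence $\xi=h$ almost surely, and $\chi(x):=F(x)-h\cdot x$ satisfies \eqref{e:cell}.
\end{proof}

\subsection{General Lagrangians}

\begin{proof}[Proof of Theorem \ref{t:HJ}]
In this proof constants depend on $d,c_0,C_0$. The integrand in \eqref{e:Lbar} is jointly convex in $(f,\nabla f,\phi)$, so $\bar L$ is convex. Jensen's inequality and the choice $f=1$, $\phi=y$ give $c_0|y|^2-C_0\leq\bar L(y)\leq C(1+|y|^2)$. Consequently
\begin{equation}\label{e:Llip}
|\bar L(y)-\bar L(y')|\leq C(1+|y|+|y'|)\,|y-y'|.
\end{equation}

Let $0<\epsilon<1$, and choose $f\in\F$ and $\phi\in\Phi_y$ within $\epsilon$ of the infimum in \eqref{e:Lbar}. Since $\phi$ is divergence-free, $\E[\phi\cdot\nabla\ln f]=0$. As in \cite{Sch88,Rue14}, the energy of the drift therefore splits:
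\[
\E\Big[\frac{|\phi|^2+|\nabla f|^2/4}{f}\Big]=\E\Big[\frac{|\phi+\nabla f/2|^2}{f}\Big]\leq C(1+|y|^2).
\]
The inequality follows from the lower bound in (L). With $g:=(|\phi|+|\nabla f|)/f$ we obtain $\E[f(1+g)^2]\leq C(1+|y|^2)$.

Let $X$ be traceless with $|X|\leq1/2$, and let $T_t=e^{tX}$ for $|t|\leq1$. Put $f_t(\omega):=f(T_{-t}\omega)$ and $\phi_t(\omega):=T_t\phi(T_{-t}\omega)$. The map $T_{-t}$ preserves $\P$, and $T_{-t}\tau_x=\tau_{T_{-t}x}T_{-t}$. Hence $f_t\in\F$, $\phi_t\in\Phi_{T_ty}$, and $\nabla f_t(\omega)=T_{-t}^\top\nabla f(T_{-t}\omega)$. It follows that
\[
\bar L(T_ty)\leq\E\big[f\,L(b_t,T_t\omega)\big],\qquad b_t:=\frac{T_t\phi+T_{-t}^\top\nabla f/2}{f}.
\]
We have $|\partial_t^lb_t|\leq2|X|^lg$ for $l=0,1,2$. So (L) and the chain rule bound the second derivative of $t\mapsto L(b_t,T_t\omega)$ by $C|X|^2(1+g)^2$. Taking the second difference in $t$ and letting $\epsilon\to0$, we get
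\[
\bar L(e^Xy)+\bar L(e^{-X}y)-2\bar L(y)\leq C(1+|y|^2)\,|X|^2 .
\]
For $|z|\leq|y|/4$ the asserted inequality follows from \eqref{e:Llip} with $X$ as in \eqref{e:X}. For $|z|>|y|/4$ it follows from \eqref{e:Llip} alone.

Finally, suppose $\bar{\mathcal H}(h)>\min\bar{\mathcal H}$. Then any subgradient $y$ of $\bar{\mathcal H}$ at $h$ is nonzero, and $h$ is a subgradient of $\bar L$ at $y$. By \eqref{e:legendre}, every $h'\neq h$ with $\bar{\mathcal H}(h')\leq\bar{\mathcal H}(h)$ satisfies $y\cdot(h'-h)<0$. So $h$ is an extreme point of its sublevel set.
\end{proof}

\end{document}
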